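\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\hp{\mathfrak h}
\def\jz{\langle\zeta\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\title{Singular sets of $G_2$-instantons:\\ segments with free ends, and lines that break into points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct singular $G_2$-instantons for the Euclidean $G_2$-structure by solving an elliptic system on a half-plane. There are three results. 1. There is an irreducible instanton on $\R^7$ whose singular set is a compact line segment. Hence every finite union of segments and points is a singular set. 2. An isolated singular point can open into a segment. 3. A line of singularities can break into any prescribed finite set of conical points on that line, with energy bounded independently of their number.
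\end{abstract}
\tableofcontents

\section{Introduction}

Donaldson and Thomas \cite{DT} proposed to study a $7$-manifold with a $G_2$-structure $(\phi,\psi)$ through the solutions of
\begin{equation}\label{inst}
F_A\wedge\psi=0 .
\end{equation}
Tian's compactification \cite{Tian} of the moduli space brings in solutions with singularities, which are expected to have codimension at least six. The standard models are cones, singular at one point, and Hermitian Yang--Mills connections on $\C^3$ times $\R$, singular along whole lines. Wang \cite{W1} developed a deformation theory for the first kind, and asked whether the singular points survive a perturbation. He studied singular circles in \cite{W2,W3}. These theories fix the topology of the singular set in advance, which leaves a more basic question.

\medskip
\textit{Which sets occur as singular sets of $G_2$-instantons, and how can they change in a family?}
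\medskip

For the Hermitian Yang--Mills connections of reflexive sheaves \cite{BS}, the singular set is an analytic subvariety. The bubbling locus of a sequence of instantons is a closed current \cite{Tian}. Both facts suggest that a singular curve of a $G_2$-instanton cannot simply stop. Our main result is that it can, even in flat space. We write $\R^7=\R\times\C^3$, call $\R\times\{0\}$ the axis, and let $\rho$ be the distance to it.

\begin{thm}\label{A}
There is an irreducible $SU(6)$ $G_2$-instanton on Euclidean $\R^7$ whose singular set is exactly $[-1,1]\times\{0\}$. It satisfies $|F|\le C\rho^{-2}$, so its energy in $B_R$ is at most $CR^3$. At each interior point of the segment, the tangent connection is the sum of three copies of the Fubini--Study cone.
\end{thm}

\begin{cor}\label{graph}
Every finite union of points and compact line segments in $\R^7$ is the singular set of a $G_2$-instanton on $\R^7$, with structure group $SU(N)$ for some $N$.
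\end{cor}

\begin{rmk}
So \textbf{the singular set need not be a real analytic set or support a cycle, and it obeys no balancing law at its vertices}. To our knowledge no singular set with a free end was known. Pulling back to $\R^8$ gives a $Spin(7)$-instanton singular along a strip.
\end{rmk}

The next two theorems show that the dimension of the singular set can jump in both directions.

\begin{thm}\label{B}
On the tube $\{\rho<\frac12\}$ there is a family $A_s$, $0\le s\le1$, of irreducible $SU(6)$ $G_2$-instantons, continuous in $C^\infty_{loc}$ off the axis and with $|F|\le C\rho^{-2}$, such that $A_0$ has exactly one singular point, while for $s>0$ the singular set of $A_s$ is a segment of positive length. These segments shrink to the point as $s\to0$.
\end{thm}

\begin{thm}\label{C}
Let $K\subset(-1,1)$ be finite and non-empty. For all small $\delta>0$ there is an irreducible $SU(3)$ $G_2$-instanton $A_\delta$ on the unit ball with the following properties.
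\begin{itemize}
\item Its singular set is exactly $K\times\{0\}$.
\item At each singular point the curvature is $O(r^{-2})$, and the tangent connection is unique. It is the cone over the canonical connection of $S^6$ or over its dual.
\item Its energy is bounded by a constant independent of $K$ and $\delta$.
\item As $\delta\to0$, it converges off the axis to the sum of a trivial line bundle and the Fubini--Study cone, which is singular along the whole axis.
\end{itemize}
\end{thm}

\begin{rmk}
The singularities in Theorem \ref{C} are of the conical type studied in \cite{W1,Yang}. Thus \textbf{the energy, the structure group and the tangent connections together do not bound the number of singular points}. Remark \ref{many} gives arbitrarily many singular segments for the group $SU(6)$.
\end{rmk}

\begin{rmk}
All our examples are stationary and admissible in the sense of \cite{Tian,TT}. We do not claim that they are limits of smooth instantons, and we construct no example on a closed manifold. In Theorems \ref{B} and \ref{C} the $G_2$-structure is fixed and the boundary values vary.
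\end{rmk}

The key to the proofs is that \textbf{a class of $SU(3)$-invariant instantons is governed by an elliptic system with a comparison principle}. For the group $SU(3)$ it is the single equation
\[
\Delta h=3\rho^{-5}\,h\,|\nabla h|
\]
on a half-plane, and for $SU(6)$ it is a pair of such equations. A solution without critical points gives an instanton off the axis. Our second observation is that \textbf{the instanton extends across a point of the axis exactly when all components of $h$ have the same sign near that point}. Singular sets are therefore located by the ends of nodal lines. One nodal line produces a singular point. Two nodal lines of different components, ending at different places, produce a segment.

Historically, reduction to a half-plane goes back to Witten's multi-instantons on $\R^4$ \cite{Wit}. Invariant connections over $S^5$ of the kind used here appear in \cite{LPSS}. The canonical connection on $S^6$ is studied in \cite{Xu,CH}, and conically singular instantons in dimension six in \cite{GW}. For $G_2$-metrics, Chen \cite{Chen} gave evidence that a circle of nodes should break into isolated conical points; Theorem \ref{C} proves a local gauge-theoretic analogue. Simon \cite{Simon} prescribed far more general singular sets for stable minimal hypersurfaces, by changing the ambient metric. Our count of critical points follows the method of \cite{HW,Al}, and the iteration in Lemma \ref{mono} is modelled on \cite{DSS}.

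This article is organized as follows. Section \ref{setting} fixes the notation. Section \ref{local} contains the reduction, the Dirichlet problem and the analysis at the axis. Theorem \ref{A} is proved in Section \ref{global}, and Theorems \ref{B} and \ref{C} in Section \ref{pert}. The algebraic computations are in the Appendix.

\section{Definitions and Setting}\label{setting}

We use coordinates $(x,z)\in\R\times\C^3$, $\rho=|z|$, and the forms
\[
\phi=dx\wedge\omega+\re\Omega,\qquad \psi=\tfrac12\omega^2-dx\wedge\im\Omega .
\]
Let $\hp=\{(x,\rho):\rho>0\}$, $\zeta=x+i\rho$ and $\jz=|\zeta+i|$. We identify $y\in\R$ with the point $(y,0)$ of the axis. Polar coordinates about a point of the axis are $(r,\vartheta)$, with $\rho=r\sin\vartheta$. On $\hp$, the operators $\nabla$ and $\Delta$ are the flat ones.

\begin{Def}
Let $A$ be a smooth solution of (\ref{inst}) off the axis. A point of the axis is \textbf{regular} if the bundle and the connection extend smoothly across it, and \textbf{singular} otherwise. Such extensions are unique, so $A$ is an instanton on the complement of its singular set. We put $\Theta(y,r)=r^{-3}\int_{B_r(y)}|F_A|^2$.
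\end{Def}

If $|F_A|\le C\rho^{-2}$, then $A$ is a stationary Yang--Mills connection. Indeed, cutting off a variation at $\rho\sim\tau$ produces an error $O(\tau^{-1}\int_{\rho<2\tau}\rho^{-4})=O(\tau)$. Besides standard elliptic theory \cite{GT}, we use the following facts.
\begin{itemize}
\item[(F1)] \cite{Price} For a stationary connection, $\Theta(y,r_2)-\Theta(y,r_1)=c\int_{B_{r_2}\setminus B_{r_1}}r^{-3}|\iota_{\partial_r}F|^2$, with a constant $c>0$.
\item[(F2)] \cite{Nak} If a Yang--Mills connection is smooth on a ball of radius $r$ and $r^{-3}\int|F|^2$ is small enough, then $r^2|F|\le C$ at the centre.
\item[(F3)] \cite{TT} Let a stationary Yang--Mills connection on a trivial bundle be smooth off a closed set of finite $3$-dimensional measure. If $\Theta(y,r)$ is small enough, then after a gauge transformation it extends smoothly over a neighbourhood of $y$.
\item[(F4)] \cite{HW} Let $u$ be a non-constant $C^2$ function on a plane domain with $|\Delta u|\le C|\nabla u|$ locally. Near a critical point $\zeta_0$ we have $u=u(\zeta_0)+\re\big(c(\zeta-\zeta_0)^m\big)+o(|\zeta-\zeta_0|^m)$, with $c\ne0$ and $m\ge2$. This expansion may be differentiated once.
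\end{itemize}

Write $S^5=SU(3)/SU(2)$, where $SU(2)$ fixes the first vector of the basis $e_0,e_1,e_2$. The Maurer--Cartan form is
\[
\theta=i\eta\,\mathrm{diag}(1,-\tfrac12,-\tfrac12)+\kappa+\sum_{a=1}^2(\theta_aE_{a0}-\bar\theta_aE_{0a}),\qquad \kappa\in\mathfrak{su}(2).
\]
Let $n\in\{1,2\}$, and let $\sigma$ be the representation of $SU(3)$ on $V=S^n\C^3$. Under $SU(2)$ it splits as $V_0\oplus\dots\oplus V_n$, where $V_j$ is irreducible of dimension $j+1$. Let $\Pi_j$ be the projections. We have $T_a:=\sigma(E_{a0})=\sum_{j=1}^nT_a^j$, with $T^j_a:V_{j-1}\to V_j$. Computing on monomials gives
\[
H_j:=\sum_a[T_a^j,T_a^{j*}]=(n-j+1)\big(j\Pi_j-(j+1)\Pi_{j-1}\big).
\]

\begin{Def}(The ansatz)
Given real functions $w_j$ and complex functions $\alpha_j$ of $(x,\rho)$, for $1\le j\le n$, put
\begin{equation}\label{ansatz}
\begin{gathered}
A=\sigma(\kappa)+iP\eta+Y-Y^*,\qquad P=-\tfrac12\sum_jw_jH_j,\qquad Y=\sum_aY_a\theta_a,\\
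Y_a=\sum_j\big(\re\alpha_j\;T_a^j+i\im\alpha_j\;\epsilon_{ab}T_b^{j*}\big).
\end{gathered}
\end{equation}
Here $\epsilon_{12}=-\epsilon_{21}=1$, and $b$ is summed. This is an invariant $SU(V)$-connection on the bundle $SU(3)\times_{SU(2)}V$, pulled back to the complement of the axis. The bundle is trivial, since $V$ is an $SU(3)$-module. Changing the sign of an $\alpha_j$ is a gauge transformation.
\end{Def}

One checks that $[P,T_a^j]=-\frac32(Qw)_jT_a^j$, where
\[
Q=1\quad(n=1),\qquad Q=\begin{pmatrix}2&-1\\-\frac23&\frac53\end{pmatrix}\quad(n=2).
\]
\textbf{The rows of $Q$ sum to $1$, its off-diagonal entries are negative, and $Q^{-1}$ has positive entries.} Throughout, $h_j=\rho^4w_j$.

\section{Local theory}\label{local}

\subsection{Reduction to the half-plane}

\begin{prop}\label{red}
The connection (\ref{ansatz}) is a $G_2$-instanton if and only if
\begin{equation}\label{first}
(\partial_\rho+i\partial_x)h_j=4\rho^3\alpha_j^2,\qquad
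\rho(\partial_\rho-i\partial_x)\alpha_j+\tfrac32\alpha_j=\tfrac32(Qw)_j\,\bar\alpha_j .
\end{equation}
In that case
\begin{equation}\label{lower}
\rho^2|F_A|\ge c\sum_j\big|1-|w_j|\big| .
\end{equation}
\end{prop}

The proof is deferred to Appendix A. Applying $\partial_\rho-i\partial_x$ to the first equation in (\ref{first}) gives
\begin{equation}\label{sys}
\Delta h_j=3\rho^{-5}\,|\nabla h_j|\,(Qh)_j .
\end{equation}
Conversely, let $h$ solve (\ref{sys}) on a simply connected domain, and suppose that no $h_j$ has a critical point. Then $h$ is smooth, the first equation in (\ref{first}) defines $\alpha_j$ up to sign, and the second follows. So \textbf{$h$ determines an instanton}.

The system (\ref{sys}) is invariant under translations and reflections in $x$, under $h\mapsto-h$, and under $h\mapsto\lambda^{-4}h(\lambda\,\cdot)$. If $G$ solves it for $n=1$, then $(G,G)$ solves it for $n=2$.

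\begin{exm}\label{ex}
(a) For $n=1$ and $w=\alpha=0$ we get $A^0=\C\oplus E$. Here $E$ is the rank two bundle with connection $\kappa$. It is the trace-free part of the pull-back of $T\mathbb P^2$, and we call it the Fubini--Study cone.

(b) For $w_j=\alpha_j=1$ we get the flat connection $\sigma(\theta)$. For $w_j=-1$, $\alpha_j=i$ we get the flat connection of the dual representation.

(c) Tensor the flat rank three connection with $w=-1$ by $E$. The result has isotropy representation $V_0\oplus V_1\oplus V_2$, and $P$ has eigenvalues $\frac12,-1,\frac12$ on these summands. Its $Y$ maps $V_0\oplus V_2$ to $V_1$. By Schur's lemma it has the form (\ref{ansatz}) in a suitable gauge, with $w_j=\alpha_j^2$ and $w=(\frac14,-\frac12)$. So this constant solution is $E\oplus E\oplus E$.

(d) For $n=1$, the function $h_*=x\rho^4/r$ solves (\ref{sys}), with $\alpha=\cos^3\frac\vartheta2+i\sin^3\frac\vartheta2$. It is the cone over the canonical connection of $S^6$, and $-h_*$ is its dual. To see this, regard the moving frame $e_0,e_1,e_2$ as $(1,0)$-vectors in $\C\otimes\R^7$. Then $T^{1,0}S^6$ has the unitary frame
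\[
\cos^2\tfrac\vartheta2\,e_0-\sin^2\tfrac\vartheta2\,\bar e_0-\tfrac{\sin\vartheta}{\sqrt2}\,\partial_x,\qquad
\cos\tfrac\vartheta2\,e_a+c\sin\tfrac\vartheta2\,\epsilon_{ab}\bar e_b ,
\]
for a constant $c=\pm i$. The canonical connection is the projection of the trivial one to this sub-bundle. In this frame it has the form (\ref{ansatz}), with $w=\cos\vartheta$.
\end{exm}

Suppose that $|w_j|\le\frac43$ on the disc of radius $\rho/2$ about a point $(x,\rho)$. After rescaling, each $h_j$ solves a linear equation with bounded drift, and each $\alpha_j$ solves a Cauchy--Riemann equation with H\"older coefficients. Interior estimates and the formula (\ref{curv}) for $F_A$ give, at the centre,
\begin{equation}\label{upper}
\rho|\nabla w|+|\alpha|^2+\rho^2|\nabla\alpha|^2\le C\sup_{\rm disc}|w|,\qquad |F_A|\le C\rho^{-2},
\end{equation}
with an absolute constant $C$. By (\ref{first}), all higher derivatives of $(w,\alpha)$ are bounded as well. In particular rescalings have subsequences that converge smoothly off the axis.

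\begin{lem}\label{irr}
If the $\alpha_j$ vanish nowhere, and the axis contains both a regular and a singular point, then $A$ is irreducible.
\end{lem}

The proof is in Appendix B.

\subsection{The Dirichlet problem}

A subsolution of (\ref{sys}) satisfies it with $\ge$ in place of $=$, and a supersolution with $\le$. A scalar barrier is understood to be used in every component.

\begin{lem}\label{comp}
Let $\underline h$ be a subsolution and $\overline h$ a supersolution on a bounded open set $U\subset\hp$, both continuous on $\bar U$. Then $\underline h_j-\overline h_j\le\max_k\max_{\partial U}(\underline h_k-\overline h_k)_+$. Moreover, if $n=2$ and a solution has $h_1\ge h_2$ on $\partial U$, then $h_1\ge h_2$ in $U$.
\end{lem}

\begin{proof}
The difference $v=\underline h-\overline h$ satisfies $\Delta v_j\ge b_j\cdot\nabla v_j+c_j(Qv)_j$, with locally bounded $b_j$ and $c_j\ge0$. Suppose that $m=\max_k\max v_k>0$ is attained by $v_j$ at an interior point. Since $(Qv)_j\ge Q_{jj}(v_j-m)$, the strong maximum principle gives $v_j\equiv m$ on that component of $U$. This proves the first claim. For the second, $u=h_2-h_1$ solves $\Delta u=b\cdot\nabla u+8\rho^{-5}|\nabla h_1|\,u$.
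\end{proof}

The function $\frac43|\zeta-y|^4$ is a supersolution. Hence a solution that vanishes on the axis satisfies
\begin{equation}\label{KO}
|h_j|\le\tfrac43R^4\ \text{ on }\ |\zeta-y|=R\ \text{ for all }j\quad\Longrightarrow\quad|w_j(y,\rho)|\le\tfrac43\ \text{ for }\ \rho\le R .
\end{equation}

\begin{lem}\label{dir}
Let $U\subset\hp$ be a rectangle or a half-disc standing on the axis. Let $g$ be Lipschitz on $\bar U$, with $|g_j|\le\Lambda\rho$. Then (\ref{sys}) has a unique solution $h\in C^2(U)\cap C(\bar U)$ equal to $g$ on $\partial U$, and $|h_j|\le\Lambda\rho$.
\end{lem}

\begin{proof}
Replace $\rho^{-5}$ by $(\rho+\tau)^{-5}$, and truncate $(Qh)_j$ at height $3\sup|g|$. The right side becomes a continuous map $H^1\to L^2$ of linear growth. Multiply it by any constant in $[0,1]$. Each component of a solution then solves a linear equation with bounded drift. So $|h_j|\le\sup|g|$, and the truncation is inactive. Testing with $h-g$ bounds $h$ in $H^1$, and the Leray--Schauder theorem gives a solution.

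The proof of Lemma \ref{comp} applies to the modified system, and $\Lambda\rho$ is a supersolution. Hence $|h_j|\le\Lambda\rho$. Let $\tau\to0$, using interior estimates and boundary H\"older estimates away from the axis.
\end{proof}

Small solutions are nearly harmonic outside a thin layer along the axis. The next lemma measures the effect of that layer.

\begin{lem}\label{approx}
Let $k=0$ and $U\subset\hp$, or let $k=1$ and $U\subset\hp\cap\{x>0\}$. Let $v\in C^2(U)\cap C(\bar U)$ be bounded and vanish on $\partial U$. Suppose that
\[
|v|\le C_0\delta\rho\jz^k,\qquad|\Delta v|\le C_0\delta\jz\rho^{-4}\big(|\nabla v|+\delta\jz^k\big).
\]
If $\delta\le\delta_0(C_0)$, then $|v|\le C_1\delta^{4/3}\jz^{k+1/3}$, where $C_1$ depends only on $C_0$.
\end{lem}

\begin{proof}
Let $\Psi=\re(-i(\zeta+i))^{1/3}$ if $k=0$, and $\Psi=\re(e^{-i\pi/4}(\zeta+i))^{4/3}$ if $k=1$. It is harmonic, and $\frac12\le\Psi/\jz^{k+1/3}\le1$ on $U$. Put $\Lambda^3=16C_0$ and $C_1=2C_0\Lambda+4C_0\Lambda^{-2}$. The claim is immediate outside $U'=U\cap\{\rho^3>\Lambda^3\delta\jz\}$. On $U'$ consider
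\[
B=C_1\delta^{4/3}\Psi-2C_0\delta^2\jz^{k+1}\rho^{-2}.
\]
We have $B\ge C_0\Lambda\delta^{4/3}\jz^{k+1/3}$. So $B\ge|v|$ on $\partial U'$ and near infinity. For small $\delta$, direct computation gives
\[
|\nabla B|\le\big(\tfrac43C_1\delta^{1/3}+\tfrac12\big)\delta\jz^k\le\delta\jz^k,\qquad\Delta B\le-4C_0\delta^2\jz^{k+1}\rho^{-4}.
\]
At an interior maximum of $\pm v-B$ we would have $|\nabla v|=|\nabla B|$, and therefore $\pm\Delta v>\Delta B$. This is impossible, so $|v|\le B$.
\end{proof}

In particular, let the $p_j$ be harmonic, with $|p_j|\le C\rho$ and $|\nabla p_j|\le C$, on a domain where $\rho$ is bounded. Let $h$ be a solution with boundary values $\delta p$ and $|h_j|\le C\delta\rho$. Then
\begin{equation}\label{near}
h_j=\delta p_j+O(\delta^{4/3})\quad\text{on bounded sets}.
\end{equation}

\subsection{Behaviour at the axis}

\textbf{In this subsection all solutions satisfy $|w_j|\le\frac43$ near the relevant part of the axis.} We say that $h_j$ \textbf{has sign} $\varepsilon\in\{\pm1\}$ at $y$ if $\varepsilon h_j>0$ on the intersection of $\hp$ with a neighbourhood of $y$.

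\begin{prop}\label{limit}
If each $h_j$ has a sign $\varepsilon_j$ at $y$, then $w(\zeta)\to Q^{-1}\varepsilon$ as $\zeta\to y$. The possible limits are $\pm1$ for $n=1$, and $\pm(1,1)$, $\pm(\frac14,-\frac12)$ for $n=2$.
\end{prop}

\begin{proof}
Let $\overline w_j$ and $\underline w_j$ be the upper and lower limits of $w_j$ at $y$.

\emph{Step 1.} We claim that
\begin{equation}\label{supinf}
(Q\overline w)_j\le\sgn\overline w_j\ \text{ if }\overline w_j\ne0,\qquad(Q\underline w)_j\ge\sgn\underline w_j\ \text{ if }\underline w_j\ne0 .
\end{equation}
Take points $(x_i,\rho_i)\to y$ realising $\overline w_j$. A subsequence of $\rho_i^{-4}h(x_i+\rho_ix,\rho_i\rho)$ converges in $C^2_{loc}(\hp)$. The limit is a solution with $w_k\le\overline w_k$ for all $k$, and $w_j(0,1)=\overline w_j$. At $(0,1)$ we have $|\nabla h_j|=4|\overline w_j|$. Hence $12\overline w_j\ge\Delta h_j\ge12|\overline w_j|(Q\overline w)_j$. The second inequality follows by applying the first to $-h$.

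\emph{Step 2.} We show that $u=\varepsilon_jh_j\ge c\rho^4$ near $y$. If the other component $h_k$ has the opposite sign, then (\ref{supinf}) gives $\limsup|w_k|\le1/Q_{kk}$. Since $|Q_{jk}|/Q_{kk}\le\frac35<\frac23$, in every case
\[
\Delta u\le\big(2+6u\rho^{-4}\big)|\nabla u|/\rho
\]
on some box $\{|x-y|\le3L,\ 0<\rho\le3L\}$ on which $u>0$.

Let $|x'-y|\le L$ and $0<\tau<L/10$. Put $d=L-|\zeta-x'-i(L+\tau)|$, and consider $B=\tau^{1/2}d^{7/2}/100$ on the annulus $0<d<L/10$. There $d\le\rho$ and $\tau\le\rho$, so
\[
B\le\rho^4/100,\qquad\Delta B\ge\big(\tfrac52-\tfrac19\big)|\nabla B|/\rho .
\]
Thus $B-u$ has no positive interior maximum. On the outer circle $B=0$. The inner circle stays in a fixed compact subset of the box, so $B\le u$ there when $\tau$ is small. Hence $u(x',2\tau)\ge\tau^4/100$ for all small $\tau$, uniformly in $x'$.

\emph{Step 3.} Now (\ref{supinf}) gives $Q\overline w\le\varepsilon\le Q\underline w$. As $Q^{-1}$ has positive entries, $\overline w=\underline w=Q^{-1}\varepsilon$.
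\end{proof}

\begin{cor}\label{crit}
Suppose that no $h_j$ has a critical point. Then $y$ is regular if and only if all the $h_j$ have the same sign at $y$. Near a singular point the curvature is unbounded.
\end{cor}

\begin{proof}
If the signs exist and agree, then $w_j\to\pm1$. So the rescalings about points near $y$ converge to a flat connection of Example \ref{ex}(b), and $\rho^2|F|\to0$ at $y$. Hence $\Theta(y,r)\to0$, and (F3) applies.

Otherwise, either the signs exist and differ, or the zeros of some $h_j$ accumulate at $y$. In both cases some $|w_j|$ does not tend to $1$, and (\ref{lower}) shows that $|F|$ is unbounded.
\end{proof}

Signs can be read off at a positive height.

\begin{lem}\label{prop}
For each $0<a\le\frac1{10}$ there is a $T$ with the following property. Suppose that $\varepsilon w_j\ge a$, and $\varepsilon w_k\ge-\frac23$ for $k\ne j$, on the segment $\{|x-y|\le T\rho_0,\ \rho=\rho_0\}$. Then $h_j$ has sign $\varepsilon$ at $y$.
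\end{lem}

\begin{proof}
Assume $\varepsilon=1$. Put $c_j=a$ and $c_k=-\frac23$. Then $(Qc)_i<\sgn c_i$ for every $i$. Let
\[
\underline h_i=c_i\rho^4-X^4,\qquad X=\mu\,(|x-y|-\rho_0)_+,\qquad 0<\mu\le1 .
\]
By homogeneity, $\underline h$ is a subsolution provided that
\[
c_i-\mu^2X^2\ge(c_i^2+\mu^2X^6)^{1/2}\big((Qc)_i-X^4\big)\quad\text{for all }X\ge0 .
\]
This is clear for $X\ge2$. For $X\le2$ it holds strictly when $\mu=0$, and so it holds for small $\mu$. Take $T=1+2/\mu$. Then $\underline h\le h$ on the boundary of the rectangle below the segment. By Lemma \ref{comp}, $h_j\ge a\rho^4$ near $y$.
\end{proof}

\begin{cor}\label{signs}
(i) If every $h_j$ has a sign at $y$, then every solution sufficiently close to $h$, locally uniformly in $\hp$, has the same signs at $y$.

(ii) Suppose that $h=\delta p+O(\delta^{4/3})$ near $y$, where $p$ is smooth and vanishes on the axis, and $\partial_\rho p_j(y,0)\neq0$. For small $\delta$, the function $h_j$ has the sign of $\partial_\rho p_j(y,0)$ at $y$. This is uniform over compact families of such $p$ and $y$.
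\end{cor}

\begin{proof}
For (i), the limits in Proposition \ref{limit} satisfy the hypotheses of Lemma \ref{prop} strictly, with $a=\frac1{10}$. For (ii), take $\rho_0=\Lambda\delta^{1/3}$. At height $\rho_0$ and near $y$,
\[
w_i=\Lambda^{-3}\big(\partial_\rho p_i(y,0)+O(\Lambda^{-1})+o(1)\big).
\]
Fix $\Lambda$ large. This fixes $a$ and $T$, and $T\rho_0\to0$ as $\delta\to0$.
\end{proof}

\section{Global theory}\label{global}

\subsection{Monotone solutions}

\begin{lem}\label{mono}
Let $n=2$, and let $h$ be a solution on $\R\times(0,m)$, $m\le\infty$, with $|w_j|\le\frac43$, $h_1\ge h_2$ and $\partial_xh_j\ge0$. Suppose that both components have sign $-$ at one point of the axis, and both have sign $+$ at another. Then $h$ defines an irreducible instanton whose singular set is a compact interval $[x_-,x_+]$, possibly a point. At every interior point of this interval the signs are $(+,-)$.
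\end{lem}

\begin{proof}
By (F4), $\partial_xh_j$ would change sign near a critical point. So there are none. By monotonicity and Corollary \ref{crit}, the regular points form two half-lines: $(-\infty,x_-)$, where both signs are $-$, and $(x_+,\infty)$, where both are $+$. Lemma \ref{irr} gives irreducibility.

We claim that if $h_2(y,\rho_i)\ge0$ for a sequence $\rho_i\to0$, then $y\ge x_+$. By monotonicity, this implies that $h_2$ has sign $-$ at every point to the left of $x_+$. The same argument shows that $h_1$ has sign $+$ to the right of $x_-$.

To prove the claim, differentiate (\ref{sys}). Since $\partial_xh_1\ge0$, the function $v=\partial_xh_2\ge0$ satisfies $\Delta v\le C|\nabla v|/\rho+Cv/\rho^2$. It is not identically zero. The weak Harnack inequality along chains of discs gives $v\ge c\rho^N$ for $y\le x\le y+2$ and small $\rho$, with some $c,N>0$.

Suppose that $h_2(y',\rho_0)\ge0$, with $y\le y'\le y+1$ and $\rho_0$ small. Where $h_2<0$ we have $(Qh)_2\le h_2<0$, so the negative part of $h_2$ is subharmonic. It is bounded on the half-strip $\{x\ge y',\ \rho\le\rho_0\}$, and vanishes on its top and bottom. Hence $h_2\ge-Ce^{-(x-y')/\rho_0}$ there. Integrating $v$ from $y'+\sqrt{\rho_0}$ to $y'+2\sqrt{\rho_0}$, we find
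\[
h_2\ge-Ce^{-1/\sqrt{\rho_0}}+c\sqrt{\rho_0}\,(\rho_0/2)^N>0\quad\text{for }x\ge y'+2\sqrt{\rho_0},\ \ \rho_0/2\le\rho\le\rho_0 .
\]
Repeat this with $\rho_0/2,\rho_0/4,\dots$. Starting from $(y,\rho_i)$, we get $h_2>0$ on $\{x\ge y+C\sqrt{\rho_i},\ \rho\le\rho_i\}$. Thus $x_+\le y$.
\end{proof}

\subsection{An entire solution of the scalar equation}

\begin{lem}\label{G}
For small $\delta$, equation (\ref{sys}) with $n=1$ has a solution $G$ on $\hp$ such that
\[
|G|\le\delta|x|\rho,\qquad0\le\partial_xG\le4\delta\rho,\qquad|\nabla G|\le C\delta\jz,\qquad|G-\delta x\rho|\le C\delta^{4/3}\jz^{4/3}.
\]
\end{lem}

\begin{proof}
Let $G_L$ be the solution on $(0,L)^2$ with boundary values $\delta x\rho$. This function is a supersolution in the quadrant, so $0\le G_L\le\delta x\rho$, and $G_L$ decreases in $L$. Lemma \ref{approx} with $k=1$ applies to $\delta x\rho-G_L$. The limit $G$ therefore satisfies the first and last estimates in the quadrant.

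Let $u\le\delta x\rho$ be a subsolution on a smaller quadrant $\{x>x_0\geq0,\ \rho>\rho_0\geq0\}$, vanishing on its boundary. Comparison with each $G_L$ gives $u\le G$. We apply this to
\[
G(x-\tau,\rho),\qquad G(x,\rho-\tau),\qquad\lambda^{-4}G(\lambda x,\lambda\rho)\qquad(\tau>0,\ \lambda>1).
\]
The second is a subsolution because $\rho^{-5}$ is decreasing. We obtain $G_x\ge0$, $G_\rho\ge0$ and $xG_x+\rho G_\rho\le4G$. Hence $G_x\le4\delta\rho$.

The odd extension in $x$ is a solution on $\hp$. By (\ref{KO}) with large $R$, we have $|G|\le\frac43\rho^4$. The interior gradient estimate now gives the bound on $|\nabla G|$.
\end{proof}

\subsection{The singular segment}

\begin{proof}[\textbf{Proof of Theorem \ref{A}}]
Let $n=2$ and $G^\pm(x,\rho)=G(x\pm1,\rho)$. Then $0\le G^+-G^-\le8\delta\rho$. We look for a solution close to $(G^+,G^-)$.

First we work on a strip $\R\times(0,m)$. Let $\tau_L:[-L,L]\to[-1,1]$ be Lipschitz, equal to $-1$ for $|x|\le L-1$ and to $1$ at $x=\pm L$. On $(-L,L)\times(0,m)$, solve (\ref{sys}) with boundary values $\big(G^+,\,G(x+\tau_L(x),\rho)\big)$. By Lemma \ref{comp}, the solution $h^L$ satisfies
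\begin{equation}\label{sand}
G^-\le h_2\le h_1\le G^+ .
\end{equation}
A subsequence converges, as $L\to\infty$, to a solution $h$ on the strip. It satisfies (\ref{sand}) and has boundary values $(G^+,G^-)$. For $\tau>0$, the translate $h(x-\tau,\rho)$ lies below the boundary values of every $h^L$. So it lies below $h^L$, and hence below $h$. Thus $\partial_xh_j\ge0$.

Let $v$ be $h_1-G^+$ or $h_2-G^-$. By (\ref{sand}), $|v|\le8\delta\rho$. Also $|(Qh)_j|\le C\delta\rho\jz$ and $|(Qh)_j-G^\pm|\le C\delta\rho$. Subtracting the equations for $h_j$ and $G^\pm$ gives
\[
|\Delta v|\le C\delta\jz\rho^{-4}\big(|\nabla v|+\delta\big).
\]
By Lemma \ref{approx} with $k=0$, we have $|v|\le C\delta^{4/3}\jz^{1/3}$, \textbf{with $C$ independent of $m$}.

Let $m\to\infty$ along a subsequence. We get a solution on $\hp$ which satisfies (\ref{sand}) and is non-decreasing in $x$. On bounded sets,
\[
h_1=\delta(x+1)\rho+O(\delta^{4/3}),\qquad h_2=\delta(x-1)\rho+O(\delta^{4/3}).
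\]
By (\ref{sand}) and (\ref{KO}), $|w_j|\le\frac43$ everywhere. For small $\delta$, Corollary \ref{signs}(ii) shows that the signs at $-2$, $0$, $2$ are $(-,-)$, $(+,-)$, $(+,+)$.

By Lemma \ref{mono}, $h$ defines an irreducible instanton whose singular set is an interval $[x_-,x_+]$. This interval contains a neighbourhood of $0$, by Corollary \ref{crit}. At its interior points $w\to(\frac14,-\frac12)$, so the tangent connection is that of Example \ref{ex}(c). The curvature bound is (\ref{upper}). A translation and a dilation move the interval to $[-1,1]$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{graph}}]
The group $G_2$ is transitive on $S^6$. So rotations in $G_2$, translations and dilations carry the segment of Theorem \ref{A} to any other. For a point, use Example \ref{ex}(d). Take the direct sum of these instantons. Its singular set is the union, because the curvature of each summand is unbounded near each of its singular points.
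\end{proof}

\section{Perturbation}\label{pert}

\subsection{A point opens into a segment}

\begin{proof}[\textbf{Proof of Theorem \ref{B}}]
On the strip $\R\times(0,1)$, let $p=\arctan(\tanh x\tan\rho)=\im\log\cosh\zeta$. It is harmonic and increasing in $x$, its gradient is bounded, $|p|\le\rho$, and $\partial_\rho p(x,0)=\tanh x$. For $0\le s\le1$, exhaustion by rectangles gives a solution $h^s$ with boundary values
\[
\delta\big(p(x+s,\rho),\,p(x-s,\rho)\big),
\]
such that $|h^s_j|\le\delta\rho$ and $h^s_1\ge h^s_2$. By (\ref{KO}), $|w_j|\le\frac43$.

The inequality of Lemma \ref{comp} holds on the whole strip for any two translates of these solutions. Indeed, they are uniformly equicontinuous. So after translating in $x$ and passing to a limit, the supremum of their difference is attained, and the same proof applies. It follows that $h^s$ is non-decreasing in $x$ and depends continuously on $s$. Also $h^0_1=h^0_2$, since the boundary values agree.

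Fix $\delta$ small. By (\ref{near}) and Corollary \ref{signs}(ii), the signs of $h^s$ at $\pm2$ are $\pm(+,+)$, and the signs of $h^1$ at $0$ are $(+,-)$. So Lemma \ref{mono} gives irreducible instantons with singular sets $[x_-(s),x_+(s)]$. Moreover, $x_-(s)<x_+(s)$ exactly when the signs $(+,-)$ occur somewhere.

By Corollary \ref{signs}(i), this is an open condition on $s$. It holds at $s=1$ and fails at $s=0$. Let $s_0<1$ be the largest value at which it fails. The same corollary shows that $x_+$ is upper semicontinuous and $x_-$ is lower semicontinuous. So the segments shrink to a point as $s\downarrow s_0$. Choose the $\alpha_j$ continuously in $s$, and reparametrise $[s_0,1]$.
\end{proof}

\subsection{Nodal sets in a half-disc}

Let $D=\hp\cap\{|\zeta|<2\}$. Let $f$ be a monic polynomial of degree $k\ge0$ whose zeros are simple and lie in $(-1,1)$. Put $p_f=\im\int_0^\zeta f$. Then $|\nabla p_f|=|f|$ and $\partial_\rho p_f(x,0)=f(x)$.

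\begin{lem}\label{nodal}
Let $u$ be a component of a solution on $D$, with boundary values $\delta p_f$. Suppose that $u$ has alternating signs at points $y_0<\dots<y_k$. Then $u$ has no critical point. The points of the axis at which $u$ has a sign form $k+1$ disjoint open intervals $J_i\ni y_i$, and the sign is constant on each.
\end{lem}

\begin{proof}
The function $u$ solves $\Delta u=b\cdot\nabla u$ with locally bounded $b$, so it obeys the maximum and minimum principles. On the semicircle $\partial_\vartheta p_f=\re(\zeta f)$, and $\arg(\zeta f)$ increases strictly from $0$ to $(k+1)\pi$. So the boundary values have exactly $k+1$ critical points there. For $c\ge0$, the maximum of $|u|$ on a component of $\{|u|>c\}$ is attained at one of these points. Different components use different points.

Suppose that two points of the axis at which $u$ has a sign are joined by a path in $\{u\neq0\}$. Then $u$ has that sign throughout the region between the path and the axis. Hence the $y_i$ belong to distinct components $U_i$ of $\{u\ne0\}$, and the points of the axis belonging to $U_i$ form an interval $J_i$. By the count above there are no other components, and each $U_i\cap\{|u|>c\}$ is connected.

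Let $\zeta_0$ be a critical point, say with $c=u(\zeta_0)\ge0$. By (F4), at least four sectors meet at $\zeta_0$, with $u>c$ and $u<c$ alternately. Two sectors of $\{u>c\}$ cannot be joined within that set. Otherwise we would get a closed curve on which $u\ge c$, enclosing points where $u<c$. The same holds for $\{u<c\}$.

If $c>0$, this contradicts the connectedness of $U_i\cap\{u>c\}$. If $c=0$, then $\zeta_0$ lies in the closures of four distinct $U_i$. But each $U_i$ contains an arc from $y_i$ to the semicircle. The arc in a middle one separates the first from the last and misses $\zeta_0$. This is a contradiction.
\end{proof}

\subsection{The tangent connections}

Now let $n=1$, and let $h$ be the solution on $D$ with boundary values $\delta p_f$. We allow $f$ to range over a compact family; all constants below are uniform in it. For small $\delta$, (\ref{KO}) and $|h|\le C\delta\rho$ give $|w|\le\frac43$ on $|\zeta|\le\frac32$. By (\ref{near}) and Corollary \ref{signs}(ii), Lemma \ref{nodal} applies with $y_0=-1$ and $y_k=1$. So $h$ defines an instanton $A$.

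\begin{prop}\label{cone}
For small $\delta$, the instanton $A$ has exactly $k$ singular points in $[-1,1]$. At each of them the rescalings of $h$ converge to $h_*$ or to $-h_*$, and $|F_A|=O(r^{-2})$.
\end{prop}

\begin{proof}
Fix $y\in[-1,1]$. Let $\Theta^0$ be the constant value of $\Theta(y,r)$ for the cone $A^0$. \textbf{The main point is that the density of $A$ at $y$ is strictly less than $\Theta^0$.}

\emph{Step 1: $\Theta(y,\frac14)\le\Theta^0+C\delta\log(1/\delta)$.} Put $a=A-A^0$ and $m=\min(1,\delta\rho^{-3})$. By (\ref{upper}), $|a|\le Cm^{1/2}\rho^{-1}$ and $|d_{A^0}a|\le Cm^{1/2}\rho^{-2}$. The energy density of an instanton is a fixed multiple of $\tr(F\wedge F)\wedge\phi$, and $d\phi=0$. By Stokes' theorem, the difference of the two energies on $B_{1/4}(y)$ is a multiple of
\[
\int_{\partial B_{1/4}(y)}\tr\big(2a\wedge F_{A^0}+a\wedge d_{A^0}a+\tfrac23a\wedge a\wedge a\big)\wedge\phi .
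\]
The tube $\rho=\tau$ contributes $O(\tau^2)$, which disappears in the limit. The first term vanishes, because $F_{A^0}$ takes values in $\mathfrak{su}(2)$ and $a$ is orthogonal to $\mathfrak{su}(2)$. The rest is at most $C\int_0^1m\rho^2d\rho\le C\delta\log(1/\delta)$.

\emph{Step 2: $\Theta(y,\frac14)-\Theta(y,0+)\ge c\delta^{4/5}$.} Let $r_1=\delta^{1/10}$. Consider the sector $\frac\pi4\le\vartheta\le\frac{3\pi}4$, $r_1\le r\le\Lambda r_1$ about $y$. Near it, $|\nabla h|\le C\delta$ and so $|\Delta h|\le C\delta^2r_1^{-4}$. Together with (\ref{near}) this gives
\[
|\nabla(h-\delta p_f)|\le C(\delta^{4/3}r_1^{-1}+\delta^2r_1^{-3})=o(\delta r_1).
\]
Let $d$ be the distance from $y$ to the zeros of $f$. On the sector $|f|$ is comparable to $d+r$. So $|\alpha|^2=|\nabla h|/4\rho^3$ is comparable to $\delta(d+r)r^{-3}$, with constants independent of $\Lambda$ once $\delta$ is small. Fix $\Lambda$ so large that $|\alpha|$ falls by at least one half along each ray of the sector. Since $|\iota_{\partial_r}F|\ge c|\partial_r\alpha|/\rho$, (F1) bounds the drop of $\Theta$ from below by
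\[
c\iint|\partial_r\alpha|^2\,r\,dr\,d\vartheta\ge c\,\delta r_1^{-2}=c\,\delta^{4/5}.
\]
Steps 1 and 2 give $\Theta(y,0+)<\Theta^0$ for small $\delta$.

\emph{Step 3: the singular points are isolated.} Every sequence $\lambda\to0$ has a subsequence along which $\lambda^{-4}h(y+\lambda x,\lambda\rho)$ converges to a solution $\hat h$, together with the corresponding $\alpha$. By (\ref{upper}) and dominated convergence, the energy densities converge in $L^1_{loc}$. So $\Theta$ is constant for the limit, and (F1) shows that $\hat h=r^4g(\vartheta)$. Also $g\not\equiv0$, since the density is not $\Theta^0$. We have
\[
g''+16g=3g\,(16g^2+g'^2)^{1/2}\sin^{-5}\vartheta,\qquad|g|\le\tfrac43\sin^4\vartheta .
\]
The zeros of $g$ in $(0,\pi)$ are simple, by uniqueness for this equation. Where $g\ne0$ we have $|g|''+16|g|>0$. By Sturm comparison, each maximal interval on which $g\neq0$ is longer than $\pi/4$. So $g$ has at most two zeros, and $\hat h$ has a sign at $x=\pm1$.

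By Corollary \ref{signs}(i), $h$ has these same signs at $y\pm\lambda$, for small $\lambda$ in the subsequence. The original sequence was arbitrary, so $h$ has a sign at every point of a punctured neighbourhood of $y$. Hence consecutive intervals $J_i$ are separated by single points. These are the $k$ singular points. At such a point the signs on the two sides differ, so $g$ has exactly one zero $\vartheta_0$.

\emph{Step 4: $\hat h=\pm h_*$.} By the symmetries of (\ref{sys}), we may assume that $\vartheta_0\ge\frac\pi2$ and $g>0$ on $(0,\vartheta_0)$. Let $\tilde h$ be a positive subsolution on a sector $\vartheta_1<\vartheta<\vartheta_0$, homogeneous of degree four, with a simple zero at $\vartheta_0$. Suppose that $\tilde h/\hat h$ attains a maximum $\Lambda\ge1$ on $(\vartheta_1,\vartheta_0]$. Since $\Lambda\hat h$ is a supersolution, the strong maximum principle and Hopf's lemma show that the ratio is constant.

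If $\vartheta_0>\frac\pi2$, take $\vartheta_1=2\vartheta_0-\pi$ and $\tilde h=-r^4g(2\vartheta_0-\vartheta)$. This is a subsolution, because $\sin(2\vartheta_0-\vartheta)\le\sin\vartheta$ on the sector. The ratio is $1$ at $\vartheta_0$ and $0$ at $\vartheta_1$, which is a contradiction. So $\vartheta_0=\frac\pi2$.

Now take $\vartheta_1=0$ and $\tilde h=h_*$. The ratio tends to $1$ as $\vartheta\to0$, by Proposition \ref{limit}. Hence it never exceeds $1$. Exchanging the roles of $\hat h$ and $h_*$ gives $\hat h=h_*$ on the quadrant, and so everywhere.

The sign in $\pm h_*$ is fixed by the signs of $h$ beside $y$, so the limit is unique. It is smooth away from its vertex, and the energy densities converge in $L^1_{loc}$. Therefore (F2) gives $|F_A|=O(r^{-2})$.
\end{proof}

\subsection{A line breaks into points}

\begin{proof}[\textbf{Proof of Theorem \ref{C}}]
Let $K=\{c_1<\dots<c_k\}$. Choose $\gamma>0$ so that the intervals $[c_i-2\gamma,c_i+2\gamma]$ are disjoint and lie in $(-1,1)$. For $t$ in the cube $\{|t_i-c_i|\le\gamma\}$, let $f=\prod_i(\zeta-t_i)$, and let $h^t$ be the solution with boundary values $\delta p_f$.

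For small $\delta$, Corollary \ref{signs}(ii) shows that $h^t$ has opposite signs at $t_i-\gamma$ and $t_i+\gamma$. So the $k$ singular points $x_i(t)$ of Proposition \ref{cone} satisfy $|x_i(t)-t_i|<\gamma$. By Lemma \ref{comp}, $h^t$ depends continuously on $t$. By Corollary \ref{signs}(i), applied on both sides of $x_i(t)$, so does $x_i(t)$.

The map $t\mapsto t-x(t)+c$ therefore sends the cube continuously to itself. At a fixed point, given by Brouwer's theorem, $x(t)=c$. Let $A_\delta$ be the corresponding instanton. Proposition \ref{cone} and Example \ref{ex}(d) describe its singularities, and Lemma \ref{irr} shows that it is irreducible. The bound $|F|\le C\rho^{-2}$ in (\ref{upper}) has an absolute constant, which gives the energy bound. Finally $|w|\le C\delta\rho^{-3}$, so $A_\delta\to A^0$ off the axis.
\end{proof}

\begin{rmk}\label{many}
Take $n=2$ and boundary values $\delta(p_f,\rho)$ on $D$, where $f$ has $2N$ zeros $c_1<\dots<c_{2N}$. Lemma \ref{nodal} applies to $h_1$ with $k=2N$, and to $h_2>0$ with $k=0$. By Corollaries \ref{crit} and \ref{signs}, we get an irreducible $SU(6)$ instanton on the unit ball whose singular set consists of $N$ disjoint segments. They converge to the intervals $[c_{2i-1},c_{2i}]$ as $\delta\to0$, and the energy is bounded independently of $N$.
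\end{rmk}

\section{Appendix}

\subsection{Appendix A: Proof of Proposition \ref{red}}

Put $\omega_1=\frac i2\sum\theta_a\wedge\bar\theta_a$ and $\omega_2+i\omega_3=\theta_1\wedge\theta_2$. Then $\omega_i\wedge\omega_j=2\delta_{ij}\nu$ for a horizontal $4$-form $\nu$. The structure equations give
\[
d\eta=2\omega_1,\qquad d\theta_a=\tfrac{3i}2\eta\wedge\theta_a-\kappa_{ab}\wedge\theta_b ,
\]
and show that $d\kappa+\kappa\wedge\kappa$ is horizontal, primitive and of type $(1,1)$. Since $\omega=\rho\,d\rho\wedge\eta+\rho^2\omega_1$ and $\Omega=\rho^2(d\rho+i\rho\eta)\wedge\theta_1\wedge\theta_2$, we have
\[
\psi=\rho^4\nu+\rho^3d\rho\wedge\eta\wedge\omega_1-\rho^3dx\wedge\eta\wedge\omega_2-\rho^2dx\wedge d\rho\wedge\omega_3 .
\]
Let $Z=Y-Y^*$, $W=\frac32Y+[P,Y]$, $M=\sum_a[Y_a,Y_a^*]$ and $N=[Y_1,Y_2]$. The form $Y$ is $SU(2)$-equivariant, so the terms mixing it with $\kappa$ cancel. Hence
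\begin{equation}\label{curv}
\begin{split}
F_A={}&i\,dP\wedge\eta+dx\wedge\partial_xZ+d\rho\wedge\partial_\rho Z+i\eta\wedge(W+W^*)\\
&+i(2P+M)\,\omega_1+(N-N^*)\,\omega_2+i(N+N^*)\,\omega_3+F^- .
\end{split}
\end{equation}
Here $F^-$ is the primitive part of $\sigma(d\kappa+\kappa\wedge\kappa)-\sum[Y_a,Y_b^*]\,\theta_a\wedge\bar\theta_b$, and $F^-\wedge\psi=0$.

The terms of $F_A\wedge\psi$ that contain $\nu$ vanish exactly when
\begin{equation}\label{mom}
\rho\,\partial_\rho P+4P+2M=0,\qquad\rho\,\partial_xP=-2i(N-N^*),\qquad N+N^*=0 .
\end{equation}
The remaining terms are $\rho^2dx\wedge d\rho\wedge\eta$ times
\[
\rho\,\partial_xZ\wedge\omega_1+\rho\,\partial_\rho Z\wedge\omega_2-i(W+W^*)\wedge\omega_3 .
\]
This form is determined by its $(2,1)$-part, which vanishes exactly when
\begin{equation}\label{dirac}
\rho\,\partial_\rho Y_a+\tfrac32Y_a+[P,Y_a]=i\rho\,\epsilon_{ab}\,\partial_xY_b^* .
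\end{equation}

The matrices $M$ and $N$ commute with $SU(2)$, so they are block diagonal. Computing their diagonal blocks gives
\[
M=\sum_j\re(\alpha_j^2)H_j,\qquad N=-\tfrac i2\sum_j\im(\alpha_j^2)H_j .
\]
The $H_j$ are linearly independent. So (\ref{mom}) says that $\rho\,\partial_\rho w_j+4w_j=4\re\alpha_j^2$ and $\rho\,\partial_xw_j=4\im\alpha_j^2$. This is the first equation of (\ref{first}). Next,
\[
i\epsilon_{ab}Y_b^*=\sum_j\big(-\im\alpha_j\,T_a^j+i\re\alpha_j\,\epsilon_{ab}T_b^{j*}\big).
\]
Comparing the coefficients of $T_a^j$ and $i\epsilon_{ab}T_b^{j*}$ in (\ref{dirac}) gives the real and imaginary parts of the second equation.

For (\ref{lower}), the $\omega_1$ and $\omega_2$ components of (\ref{curv}) give $|\alpha_j^2-w_j|\le C\rho^2|F_A|$. Since $\sigma(\theta)$ is flat, the coefficient of $\theta_1\wedge\bar\theta_2$ in $F_A$ is $[T_1,T_2^*]-[Y_1,Y_2^*]$. Its block diagonal part is
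\[
\sum_j(1-|\alpha_j|^2)\,[T_1^j,T_2^{j*}] .
\]
The $j$-th commutator is non-zero on $V_j$ and vanishes on $V_k$ for $k>j$. So these commutators are linearly independent, and $\big|1-|\alpha_j|^2\big|\le C\rho^2|F_A|$. The two bounds imply (\ref{lower}). \qed

\subsection{Appendix B: Proof of Lemma \ref{irr}}

The parallel endomorphisms form a finite-dimensional $*$-algebra on which $SU(3)$ acts. An invariant element is a scalar on each $V_j$ and commutes with $Y$. As the $\alpha_j$ do not vanish, it is a scalar. The connected group $SU(3)$ fixes the centre of the algebra, so the algebra is $\mathrm{End}(\C^k)$ for an irreducible representation $\C^k$ of $SU(3)$.

Thus our bundle is $\C^k\otimes E'$, with an invariant connection on $E'$ and $k\in\{1,3,6\}$. If $E'$ has rank one, then $A$ is flat because it is trace-free, and there is no singular point. The only other case with $k>1$ is $n=2$, $k=3$. Then $E'$ has isotropy representation $V_1$. By Schur's lemma its connection agrees with that of $E$ up to a scalar $1$-form, so the whole axis is singular. Hence $k=1$. \qed

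\section{Notation and Subject Index}

\begin{center}
\begin{tabular}{|l|l|}\hline
Subject or notation & Definition\\\hline
$\hp$, $\zeta$, $\jz$, $\Theta$, regular and singular points & Section \ref{setting}\\\hline
$w_j$, $\alpha_j$, $h_j$, $P$, $Y$, $Q$ & (\ref{ansatz}) and the lines after it\\\hline
$A^0$, $E$, $h_*$ & Example \ref{ex}\\\hline
sign of $h_j$ at a point & before Proposition \ref{limit}\\\hline
$G$ & Lemma \ref{G}\\\hline
$D$, $p_f$, $J_i$ & Lemma \ref{nodal} and the lines before it\\\hline
\end{tabular}
\end{center}

\end{document}
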